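\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\BP}{\mathbb P}\newcommand{\BE}{\mathbb E}
\newcommand{\cC}{\mathcal C}\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}
\newcommand{\cT}{\mathcal T}\newcommand{\cK}{\mathcal K}
\newcommand{\I}{\mathbf 1}\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\dist}{dist}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}\DeclareMathOperator{\Arm}{Arm}

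\title{Continuity of the phase transition and noise sensitivity\\
for Voronoi percolation in every dimension\\ via decision trees}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove that critical Poisson--Voronoi percolation on $\R^d$ has no unbounded cluster, for every
$d\ge2$, and that its one-arm probability decays faster than any power of $1/\log n$. This was
previously known only in the plane. We deduce that box crossings are noise sensitive at criticality
in every dimension, and that the uncoloured tessellation carries asymptotically no information about
them. The latter statement extends to all dimensions a planar conjecture of Benjamini, Kalai and
Schramm that was proved by Ahlberg, Griffiths, Morris and Tassion. The main tools are two gluing
inequalities for the annealed model. Both are obtained from a decision tree which only queries
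locations where a black point would join the cluster under exploration.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Overview and motivation}

Last, Peccati and Yogeshwaran \cite{LPY} proved OSSS and Schramm--Steif inequalities on the Poisson
space. With these they reduced noise sensitivity in continuum percolation to a statement about the
critical point: the one-arm probability must tend to zero. They suggested Voronoi percolation as a
further application, relying on the planar estimates of \cite{Tassion}. The aim of this paper is to
prove the required statement for Voronoi percolation in all dimensions.

Let $\sigma$ and $\eta$ be independent Poisson processes on $\R^d$, $d\ge2$, of intensities $p$ and
$1-p$. Their points are called \emph{black} and \emph{white}, and we write $\omega=(\sigma,\eta)$.
The union of the black Voronoi cells is
\[
\cO=\{z\in\R^d:\dist(z,\sigma)\le\dist(z,\eta)\}.
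\]
Let $\theta_n(p)$ be the probability that $\cO$ connects $0$ to $\partial[-n,n]^d$. Put
$\theta(p)=\lim_n\theta_n(p)$ and $p_c=\inf\{p:\theta(p)>0\}$. Then $0<p_c<1$ \cite{BBQ}.

In the plane, $p_c=1/2$ \cite{BR}, the critical one-arm probability decays polynomially
\cite{Tassion}, and a proof of Cardy's formula has recently been given \cite{Cardy}. For $d\ge3$,
the subcritical phase was described by Duminil-Copin, Raoufi and Tassion \cite{DCRT} and the
supercritical phase by Dembin and Severo \cite{DS}. To our knowledge, whether $\theta(p_c)=0$ was
open in each dimension $d\geq 3$.

\begin{theorem}[No percolation at criticality]\label{t:main}
For every $d\ge2$ there is $c>0$ such that, for all large $n$,
\[
\theta_n(p_c)\le\exp\big(-e^{c\sqrt{\log\log n}}\big).
\]
In particular $\theta(p_c)=0$, and $\theta$ is continuous at $p_c$.
\end{theorem}

This is a consequence of the following criterion, which also recovers the percolation in slabs
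proved in \cite{DS} for $p>p_c$.

\begin{theorem}[Finite-size criterion]\label{t:crit}
Let $d\ge2$ and let $J\subset(0,1)$ be compact. There are $c_*>0$ and $N_0$ with the following
property. If $p\in J$, $N\ge N_0$ and
\begin{equation}\label{e:hyp}
\theta_N(p)>\exp\big(-e^{c_*\sqrt{\log\log N}}\big),
\end{equation}
then, with positive probability, $\cO\cap(\R^2\times[-N,N]^{d-2})$ has an unbounded component.
\end{theorem}

\subsection{A closer look at our main bounds}

For Bernoulli percolation, Kozma and Nitzan \cite{KN} derived $\theta(p_c)=0$ from the conjectured
inequality
\begin{equation}\label{e:KN}
\BP(o\leftrightarrow b)\ge\BP(o\leftrightarrow A)\min_{a\in A}\BP(a\leftrightarrow b).
\end{equation}
It was proved in 2026 \cite{Leder,OpenAI}, and it holds for independent hyperedges too. See
\cite{BlancR,Gouere,Jorritsma} for expositions and \cite{JLS,Pei} for extensions to the
random-cluster model and to long-range percolation.

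Inequality \eqref{e:KN} applies to Voronoi percolation once the tessellation is fixed, but that is
not enough. The probabilities $\BP(a\leftrightarrow b)$ then depend on the tessellation at all
distances from $a$, and the cluster of $o$ could visit only those $a$ for which they are small. Nor
is the annealed model a hyperedge model: deleting one white point may open an arbitrary number of
separate passages.

We therefore work with the annealed model directly, and we do not use \eqref{e:KN}. Let $A$ be a set
of unit cubes in a box of side $N$, and let $X$ be the number of them visited by the cluster of a
black point $o$. Attach an increasing event $E_a$ to each $a\in A$. Informally, we prove the
following.

\begin{enumerate}
\item[\bf(a)] If $\BP(X\ge1)\ge t$ and $\BP(E_a)\ge t$ for all $a$, then with probability at least
$(t/\log N)^C$ the cluster visits a cube $a$ for which $E_a$ occurs (Theorem \ref{t:A}).
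\item[\bf(b)] Suppose the $E_a$ are connection events that fail with probability at most $\delta$.
Then the probability that $v\le X\le e^Lv$ and that $E_a$ fails at every visited cube is at most
$CL\exp(-c\sqrt{\log(1/\delta)})$ (Theorem \ref{t:B} and Lemma \ref{l:stab}).
\end{enumerate}

For a general cluster one must take $L$ of order $\log N$ in (b), and \eqref{e:hyp} does not supply
a small enough $\delta$. We get around this by gluing in two rounds. In the first round $o$ is a
typical point. The size of its cluster varies slowly at some scale, so that $L$ is small, and we can
steer the cluster into many disjoint cones. This produces a much smaller $\delta$, with which the
second round can handle arbitrary clusters.

Several ingredients come from earlier work. The correlation inequality behind (a) and (b) is due to
van den Berg, H\"aggstr\"om and Kahn \cite{BHK}. The quantities $h(s)$ of Section \ref{s:A} are close
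relatives of the conditional connection probabilities in \cite{KN,OpenAI,Gouere}. The remark that a
missing point is intermediate between a white and a black one is used in \cite{AGMT}. Seeds, layers,
steering and the final renormalization follow the pattern of \cite{BGN,GM,KN}.

\subsection{Overview of applications}

Let $f_n$ be the indicator that $\cO\cap[0,n]^d$ connects the faces $\{x_1=0\}$ and $\{x_1=n\}$. Let
$\omega^t$ be obtained by keeping each point of $\omega$ with probability $e^{-t}$ and adding an
independent coloured Poisson process with $1-e^{-t}$ times the original intensities.

\begin{corollary}[Noise sensitivity and quenched crossings]\label{c:ns}
Let $d\ge2$ and $p_n\to p_c$, and consider $f_n$ at parameter $p_n$. Then, as $n\to\infty$:
\begin{enumerate}
\item[\rm(i)] $\Cov(f_n(\omega),f_n(\omega^t))\to0$ for every $t>0$;
\item[\rm(ii)] $\Var\big(\BE[f_n\mid\sigma\cup\eta]\big)\to0$, where $\sigma\cup\eta$ is the
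uncoloured point set.
\end{enumerate}
\end{corollary}

By \cite{BR,DCRT,DS}, the parameters $p_n$ defined by $\BE f_n=1/2$ tend to $p_c$, so the corollary
covers non-degenerate crossing events. In the plane, (ii) was conjectured in \cite{BKS} and proved
in \cite{AGMT}. Planar noise sensitivity, for various dynamics, is established in
\cite{AGMT,AB,Van,BPY}.

\subsection{Organization of the paper}

Part \ref{p:1} constructs the decision tree (Section \ref{s:tree}), proves the two gluing
inequalities (Sections \ref{s:A} and \ref{s:B}) and shows that the second applies to connection
events (Section \ref{s:stab}). Part \ref{p:2} contains the steering estimate (Section
\ref{s:steer}), the proofs of Theorems \ref{t:main} and \ref{t:crit} (Section \ref{s:proof}) and the
proof of Corollary \ref{c:ns} (Section \ref{s:ns}). Section \ref{s:further} lists what remains open.

\subsection{Some preliminaries}\label{ss:prelim}

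Throughout, $p\in J$ and $N$ is large. The constants $c,C>0$ depend only on $d$ and $J$ unless
stated otherwise, and may change from line to line. Put $\rho=\log N$ and $m=\lceil3\rho\rceil$.

A function of $\omega$ is \emph{increasing} if it does not decrease when black points are added or
white points removed. Increasing functions are positively correlated (Harris' inequality,
\cite[Theorem 20.4]{LP}). Hence, if a union of $k$ increasing events fails with probability at most
$\delta$, then one of them fails with probability at most $\delta^{1/k}$. This is the
\emph{square-root trick}.

We identify $a\in\Z^d$ with the cube $Q_a=a+[-\frac12,\frac12)^d$, and a \emph{domain}
$U\subset\Z^d$ with the union of its cubes. Norms of cubes and distances between cubes refer to
$|\cdot|_\infty$. We set $\Lambda(z,r)=\{a\in\Z^d:|a-z|_\infty\le r\}$. The \emph{grain} in $U$ of a
black point $x\in U$ is the compact convex set
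\[
G_x=\{z\in\R^d:|z-x|\le\min(\rho,\dist(z,\eta\cup U^c))\}\subset\cO .
\]
Two black points are adjacent in $U$ if their grains meet. This defines paths and clusters in $U$.
They depend only on $\omega|_U$ and they increase with $\omega$ and with $U$. Moreover:

\begin{enumerate}
\item[(L)] Consecutive points of a path lie in cubes at distance at most $m$. If $U'\subset U$, a
path in $U$ whose cubes are at distance at least $m$ from $U\setminus U'$ is a path in $U'$.
\end{enumerate}

For a black point $o$, let $\cC_U(o)$ be the set of cubes containing a point of its cluster in $U$.
For a cube $a$, let $\cC_U(a)$ be the union of $\cC_U(x)$ over the black points $x\in Q_a$. Let
$W_a$ be the event that $\Lambda(a,d)$ has no white point. On $W_a$, the grains of all black points
of $Q_a$ contain $a$. Therefore
\begin{equation}\label{e:wire}
\text{on }W_a,\quad a\in\cC_U(o)\ \text{ and }\ \Lambda(a,d)\subset U'\subset U
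\quad\text{imply}\quad\cC_{U'}(a)\subset\cC_U(o).
\end{equation}

We quote two inequalities.

\begin{enumerate}
\item[(BHK)] In independent site percolation on a finite graph, let $o,b$ be vertices that are
always open and let $\cK$ be the open cluster of $b$. Given $\{o\notin\cK\}$, any two decreasing
functions of $\cK$ are non-negatively correlated. This is the directed version of the inequality of
\cite[Section 3]{BHK}, applied after splitting each vertex into a directed edge.
\item[(D)] For a filtration $(\cF_j)$, non-negative random variables $\xi_j$ and $k\ge1$, one has
$\|\sum_j\BE[\xi_j\mid\cF_j]\|_k\le k\|\sum_j\xi_j\|_k$. This is the dual form of Doob's inequality
\cite{BDG}.
\end{enumerate}

\part{Gluing inequalities}\label{p:1}

In Sections \ref{s:tree}--\ref{s:B} we use the following setting. We are given finite domains
$U_w\subset U_b\subset U$ and a set $A\subset U_b$. The configuration in $U$ is the sum of:
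\begin{itemize}
\item a fixed finite configuration, containing a black point $o$;
\item a black Poisson process of intensity $p$ on $U_b$;
\item an independent white Poisson process of intensity $\kappa$ on $U_w$, where $c\le\kappa\le1$.
\end{itemize}
We write $\cC=\cC_U(o)$ and $X=|\cC\cap A|$.

\section{A decision tree for Voronoi clusters}\label{s:tree}

\emph{Discretization.} Subdivide the cubes of $U_b$ into small cubes of volume $\eps$ and choose a
uniform \emph{site} in each. Independently, each site is black (state $+$) with probability
$p_+=p\eps$, white (state $-$) with probability $p_-$, and absent (state $0$) with probability
$p_0=1-p_+-p_-$. Here $p_-=\kappa\eps$ in $U_w$ and $p_-=0$ elsewhere.

The resulting configuration is within $O(\eps)$ of the Poisson one in total variation. For a bounded
function $Y$, moving one site changes $\BE[Y\mid\text{sites}]$ by $O(\eps)$. By the Efron--Stein
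inequality, this conditional expectation tends to $\BE Y$ in probability as $\eps\to0$. We may
therefore argue with the sites fixed, and let $\eps\to0$ at the end.

\emph{Types.} We generate the states in two stages. A site of $U_w$ is \emph{firm} with probability
$(\kappa+p/2)\eps$. All other sites are \emph{loose}. A firm site is black with probability
$\varphi=p/(2\kappa+p)$ and white otherwise. A loose site is black with a probability $\alpha$ of
order $\eps$ and absent otherwise. The probability $p_\circ$ of being loose and black is $p\eps/2$
in $U_w$ and $p\eps$ elsewhere.

Suppose that the states of some sites and the types of the others are known. Define $G^*_x$ like
$G_x$, but with every unrevealed firm site counted as white. Then
$\bigcup_{x\text{ black}}G_x^*=\bigcup_{x\text{ black}}G_x$, because a point of the right-hand side
lies in $G^*_x$ for its nearest black point $x$. The sets $G_x^*$ do not depend on the unrevealed
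states. So, \emph{given the types, the clusters are those of independent site percolation on a fixed
graph}.

\emph{The tree.} Call an unrevealed site $y$ \emph{accessible} if it belongs to the cluster of $o$
when it is declared black and all other unrevealed sites are declared white. At each step we reveal
the state (not the type) of the first accessible site, in some fixed order. We stop when no site is
accessible. By monotonicity, a revealed black site is in the cluster of $o$ whatever the remaining
states are.

\begin{lemma}\label{l:stop}
When the tree stops, $\cC$ is determined by the revealed states.
\end{lemma}

\begin{proof}
Let $O$ be the union of the grains when all unrevealed sites are white, and let $O_o$ be its
component containing $o$. Let $G'_y$ be the grain of an unrevealed site $y$ when it alone is turned
black. When all unrevealed sites are black, the union of the grains is $O\cup\bigcup_yG'_y$, as one
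sees by considering the nearest black point. If $G'_y$ met $O_o$, then $y$ would be accessible. So
$O_o$ is also a component of this larger union, and the claim follows by monotonicity.
\end{proof}

Consider a step at which the site $y$ is revealed. Let $\cC^-\subset\cC^0\subset\cC^+$ be the values
of $\cC$ for the three states of $y$. Write $\BE'$ for expectation given the history and the types
of the other unrevealed sites, and $\av\cdot$ for the average over those types. For $w:A\to[0,1]$
put $w(\cC)=\sum_{a\in\cC\cap A}w(a)$. For $a\in A$ and $i\in\{+,0,-\}$, define
\[
Z^i=\BE'e^{-w(\cC^i)},\quad u^i=\BE'\big[\I\{a\in\cC^i\}e^{-w(\cC^i)}\big],\quad
q=1-\frac{Z^+}{Z^0},\quad q'=1-\frac{Z^+}{Z^-}.
\]

\begin{lemma}[Comparison of the three states]\label{l:three}
We have $u^+\ge(1-q)u^0$ and $\min(u^+,u^0)\ge(1-q')u^-$.
\end{lemma}

\begin{proof}
Let $i\in\{0,-\}$. Regard $y$ as loose if $i=0$ and as firm if $i=-$. In the resulting graph,
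closing $y$ gives $\cC^i$ and opening it gives $\cC^+$. Add an open vertex $b$. For each $a'\in A$,
add a \emph{mark}: a vertex adjacent to $b$ and to all vertices in $Q_{a'}$, open with probability
$1-e^{-w(a')}$. Then $e^{-w(\cC)}$ is the conditional probability that $o$ is not connected to $b$.

Let $\cK$ be the cluster of $b$ with $y$ closed, and condition on $o\notin\cK$. Given $\cK$, the
cluster of $o$ is that of the graph with $\cK$ and its neighbours deleted. So
$\BP(a\in\cC^i\mid\cK)$ is decreasing in $\cK$. Since $y$ is accessible, opening it connects $o$ to
$b$ exactly when $y$ is adjacent to $\cK$. The complement of this event is also decreasing in $\cK$.
By (BHK),
\[
\BE'\big[\I\{a\in\cC^i\}e^{-w(\cC^+)}\big]\ge(Z^+/Z^i)\,u^i .
\]
The left-hand side is at most $u^+$, and it is at most $u^0$ when $i=-$.
\end{proof}

\section{Gluing with positive probability}\label{s:A}

\begin{theorem}[First gluing inequality]\label{t:A}
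Assume that $\kappa=1-p$, that $|U_b|\le N^{d+1}$, and that all fixed black points are at distance
more than $2\rho$ from $U_w$. Let $Y_a$, $a\in A$, be increasing functions with values in $[0,1]$.
If $t\in(0,1]$, $\BP(X\ge1)\ge t$ and $\BE Y_a\ge t$ for all $a$, then
\[
\BE\max_{a\in\cC\cap A}Y_a\ge(t/\rho)^C\qquad(\max\emptyset=0).
\]
\end{theorem}

We will build random weights on $\cC\cap A$ that are positively correlated with every increasing
function and whose total has a controlled second moment.

\begin{proof}
Write $Y^*$ for the maximum. In Steps 1--4 we assume $\kappa\le p/4$ instead of $\kappa=1-p$, and we
prove
\begin{equation}\label{e:small}
\BE Y^*\ge c\,t^4/\rho^d .
\end{equation}
Fix sites for which the hypotheses hold with $t/2$ in place of $t$. Put $\iota=(t/10)^4/|U_b|$ and
$q_0=\iota/|U_b|$. Constants in $O(\cdot)$ may depend on $N$ and $t$, but not on $\eps$ or on the
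history.

\smallskip\emph{Step 1: hazard rates.} Let $A=\{a_1,\dots,a_n\}$. For $s\in(0,n]$ put
$a(s)=a_{\lceil s\rceil}$, and let $w_s(a_k)$ be the length of $(k-1,k]\cap(0,s]$. Given the history
and the types of all unrevealed sites, let $Z(s)$ be the conditional mean of $e^{-w_s(\cC)}$, and put
\[
h(s)=-\partial_s\log Z(s)\in[0,1].
\]
Let $H(s)$ be $\iota$ plus the average of $h(s)$ over the types.

At a step of the tree, use the notation of Lemma \ref{l:three} with $w=w_s$ and $a=a(s)$. The new
values are $h^i=u^i/Z^i$ and $H^i=\iota+\av{h^i}$, and the lemma gives
\begin{equation}\label{e:haz}
\Delta:=h^+-h^0\ge0,\qquad\Delta':=h^+-h^-\ge0,\qquad h^0\ge(1-q)h^- .
\end{equation}
Before the step, $h=h^0+\Delta\,\alpha(1-q)/(1-\alpha q)$ if $y$ is loose, and
$h=h^-+\Delta'\varphi(1-q')/(1-\varphi q')$ if $y$ is firm. Hence $H=H^0+O(\eps)$ and
\begin{equation}\label{e:drift}
\sum_ip_iH^i-H\ge p_\circ\av{\Delta q}+\varphi\,p_-\av{\Delta'q'}-O(\eps^2).
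\end{equation}

\smallskip\emph{Step 2: the weights.} Initially,
$\int(H-\iota)\,ds\ge\BE[1-e^{-X}]\ge t/4$. Let $M_0$ be the multiple of $H-\iota$ with
$\int M_0\,ds=t/4$. At each step put $r=M/H$ and update $M(s)$ to
\[
M^i=M+r\Big(j^i-\sum_kp_kj^k\Big).
\]
Here $j^0=0$, and
\[
j^+=\av\Delta,\quad j^-=-(H^0-H^-)_+\quad\text{if }y\in U_w;\qquad
j^+=\av{\Delta(1-q)}\quad\text{if }y\notin U_w .
\]
Then $M(s)$ is a martingale. It is non-negative for small $\eps$, since $H+j^i\ge\iota-O(\eps)$.
Also $M^-\le M^0\le M^+$. The conditional mean of $Y_{a(s)}$ is ordered in the same way, so its
product with $M(s)$ is a submartingale. Writing $M_\infty$ for the terminal value, we get
\begin{equation}\label{e:pos}
\BE\int M_\infty(s)Y_{a(s)}\,ds\ge t^2/8 .
\end{equation}

\smallskip\emph{Step 3: a potential.} Put $\Psi=\int M^2/H\,ds$, so that $\Psi_0\le t/4$. With
$x^i=H+j^i-\sum_kp_kj^k$ we have $M^i=rx^i$ and
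\[
\sum_ip_i\frac{(M^i)^2}{H^i}-\frac{M^2}H
=r^2\Big[H-\sum_ip_iH^i+\sum_ip_i\frac{(x^i-H^i)^2}{H^i}\Big].
\]
Note that $x^i-H^i=j^i-(H^i-H^0)+O(\eps)$.

If $y\in U_w$, the last sum is $p_-(H^--H^0)_+^2/H^-+O(\eps^2)$. By \eqref{e:haz},
$(h^--h^0)_+\le\min(\Delta,qh^-)$. So, by Cauchy--Schwarz, this sum is at most
$p_-\av{\Delta q}+O(\eps^2)$. Recall that $p_-\le p_\circ/2$.

If $y\notin U_w$, the sum is $p_+\av{\Delta q}^2/H^++O(\eps^2)$, which is at most
$p_+\av{\Delta q^2}+O(\eps^2)$. Here $p_+=p_\circ$.

Put $g=\av{\Delta q+\Delta'q'}$ in the first case and $g=\av{\Delta q(1-q)}$ in the second. By
\eqref{e:drift}, the conditional mean increment of $\Psi$ is at most
$-c\,\eps\int r^2g\,ds+O(\eps^2)\Psi$. There are at most $|U_b|/\eps$ steps. So, for small $\eps$,
\begin{equation}\label{e:pot}
\BE\Psi\le t/2\ \text{ at all times},\qquad\BE\sum_{\rm steps}\eps\int r^2g\,ds\le Ct .
\end{equation}

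\smallskip\emph{Step 4: the total weight.} Let $V=\int M\,ds$. The conditional variance of an
increment of $V$ is at most $p_+(\int rj^+)^2+p_-(\int rj^-)^2$, and $|j^-|\le\av{\Delta'}$. From the
definition of $h$,
\[
1-q(s)=\exp\Big(-\int_0^s\Delta\Big),\qquad1-q'(s)=\exp\Big(-\int_0^s\Delta'\Big).
\]
Changing variables, and putting $D=\log(Z^-(n)/Z^+(n))\ge\log(Z^0(n)/Z^+(n))$, we obtain
\[
\int\frac{\Delta(1-q)}{q+q_0}\,ds\le C\log\frac1{q_0},\qquad
\int\Big(\frac{\Delta}{q+q_0}+\frac{\Delta'}{q'+q_0}\Big)ds\le C\Big(D+\log\frac1{q_0}\Big).
\]

We claim that $\av D\le C\rho^d$ if $y\in U_w$. Use the graph in the proof of Lemma \ref{l:three},
with $y$ firm. Suppose that the other unrevealed sites within $2\rho$ of $y$ are closed, as is the
mark of the cube of $y$ if it has one. Then the open neighbours of $y$ are revealed black sites, which are already
connected to $o$. So opening $y$ does not connect $o$ to $b$. This decreasing event has probability
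at least $\exp(-C\rho^d-C\nu)$, where $\nu$ is the number of unrevealed firm sites within $2\rho$ of
$y$. Harris' inequality gives $D\le C\rho^d+C\nu$, and the claim follows.

Put $\Xi=\rho^d+\log(1/q_0)\le C\rho^d/t$. By Cauchy--Schwarz, the conditional variance of the
increment of $V$ is at most $C\Xi\,\eps\int r^2(g+q_0)\,ds$. As $\int r^2\le\Psi/\iota$,
\eqref{e:pot} gives $\BE V_\infty^2\le C\Xi t$.

By Lemma \ref{l:stop}, the terminal value of $H(s)$ is $\iota+\I\{a(s)\in\cC\}$. Hence
\[
\BE\int M_\infty\I\{a(s)\notin\cC\}\,ds\le\BE(n\iota\Psi_\infty)^{1/2}\le t^2/100 .
\]
With \eqref{e:pos} this yields
$t^2/10\le\BE[V_\infty Y^*]\le(C\Xi t\,\BE Y^*)^{1/2}$. This proves \eqref{e:small}.

\smallskip\emph{Step 5: the case $\kappa=1-p$.} Split the white process into independent processes
$\eta^1,\dots,\eta^k$ of intensity $(1-p)/k\le p/4$, where $k$ depends only on $J$. Let
$Y^j_a=\BE[Y_a\mid\eta^1,\dots,\eta^j]$ for $0\le j<k$, and $Y_a^k=Y_a$. Put
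$z_j=\BE\max_{a\in\cC\cap A}Y_a^j$. Then $z_0\ge t^2$.

Let $t'=z_{j-1}/4$ and $A'=\{a:Y^{j-1}_a\ge t'\}$. Then $\BP(\cC\cap A'\ne\emptyset)\ge3t'$.
Condition on all the white processes except $\eta^j$. With probability at least $2t'$, the
conditional probability that $\cC\cap A'\neq\emptyset$ is at least $t'$. In that case
\eqref{e:small} applies to $(Y_a^j)_{a\in A'}$. Thus $z_j\ge cz_{j-1}^5/\rho^d$, and $k$ iterations
finish the proof.
\end{proof}

\section{Gluing with high probability}\label{s:B}

\begin{theorem}[Second gluing inequality]\label{t:B}
Let $Y_a$, $a\in A$, be decreasing functions with values in $[0,1]$ and $\BE Y_a\le\delta<1$. Assume
that adding a white point in $U_w$ multiplies $Y_a$ by at most $\Gamma$. Then, for every
$\gamma\in(0,1]$,
\[
\gamma\,\BE\Big[e^{-\gamma X}\,\#\{a\in\cC\cap A:Y_a>\sqrt\delta\}\Big]
\le C\exp\big(-c\sqrt{\log(1/\delta)}\big),
\]
where $c$ and $C$ may also depend on $\Gamma$.
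\end{theorem}

\begin{proof}
Fix sites for which $\BE Y_a\le2\delta$ for all $a$, and take $w\equiv\gamma$. Let
$F_a=\I\{a\in\cC\}e^{-\gamma X}$. When $\BE F_a>0$, let $\mu_a$ be the probability measure with
density proportional to $F_a$. Note that $\sum_a\gamma\,\BE F_a\le1$. Define
\[
\cQ=\sum_{\rm steps}\big(\eps q^2\I\{y\text{ is absent}\}+q'^2\I\{y\text{ is white}\}\big),
\]
which does not depend on $a$.

\smallskip\emph{Step 1: $\cQ$ is small.} Given all the types, let $Z_j$ be the conditional mean of
$e^{-\gamma X}$ after $j$ steps. When a loose site is revealed, the conditional variance of
$\sqrt{Z_{j+1}}$ is at least $\alpha(1-\alpha)q^2Z_j/4$. When a firm site is revealed, it is at least
$\varphi(1-\varphi)q'^2Z_j/4$. So $\sqrt{Z_j}\,e^{c\cQ_j}$ is a supermartingale, where $\cQ_j$ is
the partial sum. Hence $\BE[e^{-\gamma X/2}e^{c\cQ}]\le1$, and for integers $k\ge1$
\[
\sum_a\gamma\,\BE[F_a\cQ^k]=\BE[\gamma Xe^{-\gamma X}\cQ^k]\le(Ck)^k .
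\]
Let $I$ be the $\mu_a$-expectation of an increment of $\cQ$ given the states revealed before that
step. Let $\bar\cQ_a$ be the sum of the $I$'s over the steps. By (D),
$\sum_a\gamma\,\BE[F_a\bar\cQ_a^k]\le(Ck^2)^k$. Optimizing over $k$ gives
\begin{equation}\label{e:tail}
\sum_a\gamma\,\BE[F_a;\bar\cQ_a>x]\le Ce^{-c\sqrt x},\qquad x>0 .
\end{equation}

\smallskip\emph{Step 2: $\mu_a$ favours the low states only slightly.} Fix $a$ and a step. Under
$\mu_a$, the site $y$ takes state $i$ with probability $p_ir_i$, where $r_i=\av{u^i}/u$ and
$u=\sum_ip_i\av{u^i}$. Also
\[
I=\big(p_0\,\eps\av{q^2u^0}+p_-\av{q'^2u^-}\big)/u .
\]
Put $B=\av{qu^0}/u$ and $B'=\av{q'u^-}/u$. By Lemma \ref{l:three},
\begin{align*}
1-r_+&=p_0(r_0-r_+)+p_-(r_--r_+)\le B+p_-B',\\
r_--1&=p_0(r_--r_0)+p_+(r_--r_+)\le B'.
\end{align*}
By Cauchy--Schwarz and $p_0\ge1/2$, we have $\eps B^2\le4I$ and $p_-B'^2\le r_-I$. As $p_-r_-\le1$,
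\begin{equation}\label{e:low}
p_+(1-r_+)_+^2+p_-\frac{(r_--1)_+^2}{\max(r_-,1)}\le CI .
\end{equation}

\smallskip\emph{Step 3: a supermartingale.} Let $Y^i$ be the $\BP$-expectation of $Y_a$ given the
history and state $i$ of $y$, and let $Y=\sum_ip_iY^i$. Then $Y^+\le Y^0\le Y^-\le\Gamma Y^0$. We
claim that
\begin{equation}\label{e:super}
\sum_ip_ir_i\sqrt{Y^i}\le e^{CI}\sqrt Y .
\end{equation}
If $Y^0=0$ there is nothing to prove. Otherwise normalize $Y^0=1$, so that $Y\in[1/2,2]$ for small
$\eps$. Write $\sqrt{Y^+}=1-b_+$ and $\sqrt{Y^-}=1+b_-$, with $0\le b_-\le\sqrt\Gamma$. The variance
of $\sqrt{Y^i}$ under $(p_i)$ is at least $p_0(p_+b_+^2+p_-b_-^2)$. So the left-hand side of
\eqref{e:super} is at most
\[
\sqrt Y+p_+\big[(1-r_+)b_+-cb_+^2\big]+p_-\big[(r_--1)b_--cb_-^2\big].
\]
The first bracket is at most $C(1-r_+)_+^2$. The second is at most
$C\min\{(r_--1)_+^2,(r_--1)_+\}$. Now \eqref{e:low} gives \eqref{e:super}.

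When the tree stops, $F_a$ is determined, so the remaining sites have their original law under
$\mu_a$. By \eqref{e:super} and Jensen's inequality, the $\mu_a$-expectation of
$\sqrt{Y_a}\,e^{-C\bar\cQ_a}$ is at most $\sqrt{2\delta}$. Hence
\[
\mu_a(Y_a>\sqrt\delta,\ \bar\cQ_a\le x)\le2\delta^{1/4}e^{Cx}.
\]
Multiply by $\gamma\,\BE F_a$, sum over $a$, and add \eqref{e:tail}. The choice
$x=\log(1/\delta)/(8C)$ concludes the proof.
\end{proof}

\section{Stability of disconnection probabilities}\label{s:stab}

A disconnection probability need not satisfy the hypothesis of Theorem \ref{t:B}: one white point
placed in a large empty region can cut many connections. We show that it has a majorant which does
satisfy the hypothesis and whose mean is still small.

Let $V_0\subset V$ be finite domains, $a\in V$ and $B\subset V$. Fix the configuration on $V_0$, and
let it be Poisson with intensities $p$ and $1-p$ on $V\setminus V_0$. Put
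$D=\{\cC_V(a)\cap B=\emptyset\}$ and $g(\eta)=\BP(D\mid\eta)$.

\begin{lemma}[Insertion of white points]\label{l:stab}
There is $\Gamma=\Gamma(d,J)$ such that
\[
\BE\sup_\xi\Gamma^{-|\xi|}g(\eta+\xi)\le2\,\BP(D)^{1/2},
\]
where $\xi$ ranges over finite sets of white points lying in cubes of $V$ at distance more than $8d$
from $V_0$.
\end{lemma}

Adjacency is a closed condition on the positions of the white points. So $g(\eta+\xi)$ is lower
semicontinuous in $\xi$, and the supremum is measurable.

\begin{proof}
For $z\in V\setminus V_0$, let $\zeta_z$ be independent and uniform in the ball $B(z,1/10)$. Let
$\Gamma_0\ge2$, and put
\[
g^\sharp=\max_{S}\Gamma_0^{-|S|}g(\eta+\zeta_S).
\]
Here $S$ ranges over sets of cubes of $V\setminus V_0$ that contain no point of $\eta$, and
$\zeta_S=\{\zeta_z:z\in S\}$.

\smallskip\emph{Step 1: shielding.} Given $\xi$, let $V_\xi$ be the set of cubes of $V$ within
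distance $8d$ of a cube meeting $\xi$. Let $S$ consist of those cubes of $V_\xi$ that contain no
point of $\eta$.

If $V_\xi$ has no black point, then adding $\xi$ to $\eta+\zeta_S$ changes no grain. Indeed, otherwise
some open ball avoiding $\eta+\zeta_S$ and $V^c$ would contain a point of $\xi$ and have a black
point on its boundary. Its radius would be at least $4d$, so it would contain a whole cube of
$V_\xi$. This is impossible, since each such cube has a white point.

Therefore
\[
g(\eta+\xi)\le\BP(D\mid\eta+\zeta_S,\ \text{no black point in }V_\xi)
\le e^{|V_\xi|}g(\eta+\zeta_S)\le(e\Gamma_0)^{|V_\xi|}g^\sharp .
\]
With $\Gamma=(e\Gamma_0)^{(16d+1)^d}$, the supremum in the lemma is at most $g^\sharp$.

\smallskip\emph{Step 2: few cubes are critical.} Call $z\in V\setminus V_0$ \emph{critical} for
$\eta$ if $Q_z$ contains exactly one white point $\zeta$, this point lies in $B(z,1/10)$, and
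$g(\eta)\ge2g(\eta-\zeta)$. Let $\nu(\eta)$ be the number of critical cubes. Let $R_z$ be the event
that every point of $B(z,1/5)$ is within $1/100$ of a black point. These events are increasing and
independent, and have a common probability $c_1\ge c$.

On $R_z$, the point $\zeta$ disconnects no pair of black points. Indeed, every point at distance at
least $1/10$ from $\zeta$ is closer to some black point than to $\zeta$. So inserting $\zeta$ changes
the union of the grains only inside $B(\zeta,1/10)$. The boundary sphere of this ball remains
covered, and each black point inside it is joined to the sphere along the ray pointing away from
$\zeta$.

For a critical $z$, Harris' inequality now gives
$\BP(D\mid\eta,R_z)\le g(\eta-\zeta)\le g(\eta)/2$. If $g(\eta)>0$, this says that
$\BP(R_z\mid\eta,D)\le c_1/2$. So, given $\eta$ and $D$, with probability at least $1/3$ at most
$3c_1\nu/4$ of the critical cubes satisfy $R_z$. Given $\eta$ alone, this has probability at most
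$e^{-c\nu}$. Hence $\nu\le C\log(3/g)$.

\smallskip\emph{Step 3.} If $S$ attains the maximum in $g^\sharp$, then all its cubes are critical for
$\eta+\zeta_S$. On the event that the cubes of $S$ have no point of $\eta$, the law of
$\eta+\zeta_S$ has density at most $C^{|S|}$ with respect to the law of $\eta$. Thus
\[
\BE g^\sharp\le\sum_S(C/\Gamma_0)^{|S|}\,\BE[g(\eta);\text{ all cubes of $S$ are critical}]
=\BE\big[g\,(1+C/\Gamma_0)^\nu\big].
\]
For large $\Gamma_0$, Step 2 bounds this by $\BE\sqrt{3g}\le2\,\BP(D)^{1/2}$.
\end{proof}

\part{Applications to the critical point}\label{p:2}

The constant $c_*$ will be chosen in Section \ref{s:proof}, and the constants $c,C$ do not depend on
it. Put
\[
T=e^{c_*\sqrt{\log\log N}},\qquad\beta=e^{-3T},\qquad K=\lceil e^{T^2}\rceil,\qquad\lambda=K^3 .
\]
As $N\to\infty$, $T$ exceeds every power of $\log\log N$ and is smaller than every positive power of
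$\log N$. In particular $\rho\le e^T$ and $\lambda=N^{o(1)}$.

\section{Seeds and steering}\label{s:steer}

For $\ell\in[\sqrt N,N]$ let
\[
F_\ell=\{a\in\Z^d:\ell\le a_1\le\ell+m,\ \ 0\le a_i\le\ell+m\text{ for }i\ge2\}.
\]
Its $d2^d$ images under signed permutations of the coordinates are called \emph{faces}. Let $E_\ell$
be the event that $\cC_{\Lambda(0,\ell+2m)}(0)$ meets $F_\ell$.

\begin{definition}
The scale $\ell$ is \emph{$\delta$-good} if there is an event $S\subset W_0$, determined by
$\Lambda(0,\ell/\lambda)$, with $\BP(S)\ge\beta$ and $\BP(E_\ell^c\mid S)\le\delta$. We call $S$ a
\emph{seed}.
\end{definition}

For $r\ge d$, let $v(r)$ be the largest integer $v$ such that
$\BP(W_0\cap\{|\cC_{\Lambda(0,r)}(0)|\ge v\})\ge\beta$. It is non-decreasing in $r$ and lies between
$1$ and $(2r+1)^d$.

In the rest of this section $U$ is a finite domain. The configuration is fixed on a subdomain $U_*$,
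where it has a black point $o$. It is Poisson on $U\setminus U_*$, and $|U\setminus U_*|\le N^{d+1}$.
We write $\cC=\cC_U(o)$.

\begin{proposition}[Target estimate]\label{p:target}
Let $\ell$ be $\delta$-good, let $L\ge1$, and let $B,B'\subset U$. Suppose that every cube $a$ within
distance $\ell/(4d)$ of $B$ satisfies $\Lambda(a,2\ell)\subset U\setminus U_*$, and that
$a+F\subset B'$ for some face $F$ depending on $a$. Then
\begin{equation}\label{e:target}
\BP\big(\cC\cap B\ne\emptyset,\ \cC\cap B'=\emptyset,\ |\cC\setminus U_*|\le e^Lv(\ell/\lambda)\big)
\le\epsilon(\delta,L):=CLe^{-c\sqrt{\log(1/\delta)}}+Ce^{-\sqrt K}.
\end{equation}
\end{proposition}

We first set up some notation. Put $U(u)=\{a\in U:\dist(a,B)>u\}$. Given an interval
$(u_K,u_0]\subset(0,\ell/(4d)]$, cut it into $K$ equal intervals $(u_j,u_{j-1}]$. The $j$th
\emph{layer} is $U(u_j)\setminus U(u_{j-1})$. Its \emph{middle} $A_j$ consists of the cubes whose
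distance to $B$ lies in the middle third of $(u_j,u_{j-1}]$.

Put $\cC_j=\cC_{U(u_j)}(o)$. Let $\cF_j$ be generated by the black points in $U(u_j)$ and the white
points in $U(u_j-m)$. We only use intervals of length at least $\ell/(12dK)$. Then a third of a
layer is much thicker than $\ell/\lambda+m$. By (L), if $\cC$ meets $B$ then $\cC_j$ meets $A_j$ for
every $j$.

\begin{lemma}[Repeated attempts]\label{l:pick}
Let $A'_j\subset A_j$ be $\cF_{j-1}$-measurable. For $a\in A_j$, let $\cT_a\in\cF_j$ be an increasing
event such that $\BP(\cT_a\mid\cF_{j-1})\ge\beta/2$ on $\{a\in A_j'\}$. Let
$I_j=\{\cC_j\cap A_j'\ne\emptyset\}$, and call $j$ \emph{successful} if $\cT_a$ occurs for some
$a\in\cC_j\cap A'_j$. Then
\[
\BP\Big(\sum_j\I_{I_j}\ge K/2\text{ and no $j$ is successful}\Big)\le e^{-\sqrt K}.
\]
\end{lemma}

\begin{proof}
Let $x_j=\BP(I_j\mid\cF_{j-1})$. By Azuma's inequality, $\sum_j(\I_{I_j}-x_j)\le K/4$ except with
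probability $e^{-K/32}$. If this holds and $\sum_j\I_{I_j}\ge K/2$, then $x_j\ge1/8$ for at least
$K/8$ indices.

Given $\cF_{j-1}$, Theorem \ref{t:A} applies in the domain $U(u_j)$. Here $U_b$ is the $j$th layer,
$U_w=U(u_j)\setminus U(u_{j-1}-m)$, and $Y_a$ is the conditional probability of $\cT_a$ given
$\cF_{j-1}$ and $\omega|_{U(u_j)}$. So, when $x_j\ge1/8$, the index $j$ is successful with
conditional probability at least $(\beta/2\rho)^C\ge e^{-CT}$. The probability that $K/8$ such
attempts all fail is at most $\exp(-Ke^{-CT}/8)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{p:target}]
We may assume that $\delta$ is small. Cut $(0,\ell/(4d)]$ into layers. Put $r=\ell/\lambda$,
$v=v(r)$ and $X_j=|\cC_j\cap A_j|$.

\smallskip\emph{Step 1: $X_j$ is large.} Apply Lemma \ref{l:pick} to the middle third of
$(u_j,u_{j-1}]$, cut in its turn into $K$ layers. Use the full middles of these layers, and the
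events $\cT_a=W_a\cap\{|\cC_{\Lambda(a,r)}(a)|\ge v\}$. By \eqref{e:wire}, a success implies
$X_j\ge v$. Hence
\begin{equation}\label{e:mass}
\BP(\cC\cap B\ne\emptyset,\ X_j<v)\le e^{-\sqrt K}.
\end{equation}

\smallskip\emph{Step 2: the past does not spoil all the visited cubes.} For $a\in A_j$, move the seed
and $E_\ell$ by a lattice symmetry to obtain events $S_a\subset W_a$ and $E_a$, where $E_a$ says that
$\cC_{\Lambda(a,\ell+2m)}(a)$ meets a translated face contained in $B'$. The event $S_a$ belongs to
$\cF_j$ and is independent of $\cF_{j-1}$. Put
\[
y_a=\BP(E_a^c\mid\cF_{j-1},S_a),\qquad y_a'=\BE[y_a\mid\eta],\qquad
y_a^*=\sup_\xi\Gamma^{-|\xi|}y'_a(\eta+\xi),
\]
where $\xi$ ranges over finite subsets of $U(u_{j-1}-m)\setminus U_*$ and $\Gamma$ is given by Lemma
\ref{l:stab}. The function $y_a^*$ is decreasing, and adding a white point multiplies it by at most
$\Gamma$.

Apply Lemma \ref{l:stab} with $V=\Lambda(a,\ell+2m)$ and $V_0=\Lambda(a,r)$, and average over the
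configurations in $S_a$. A supremum of averages is at most the average of the suprema, so
$\BE y_a^*\le2\sqrt\delta\le\delta^{1/3}$.

We now use Theorem \ref{t:B} twice, in the domain $U(u_j)$ with $A=A_j$ and
$U_b=U(u_j)\setminus U_*$. The first time, $U_w=U_b$ and $Y_a=y_a^*$. This controls the cubes with
$y'_a>\delta^{1/6}$. The second time, we condition on $\eta$ and take $U_w=\emptyset$ and
$Y_a=y_a\I\{y_a'\le\delta^{1/6}\}$. With $A'_j=\{a\in A_j:y_a\le\delta^{1/12}\}$, we obtain
\[
\BE\big[\gamma X_je^{-\gamma X_j};\ \cC_j\cap A_j'=\emptyset\big]\le Ce^{-c\sqrt{\log(1/\delta)}},
\qquad0<\gamma\le1 .
\]
Summing over $\gamma=e^{-k}/v$ for $0\le k\le\lceil L\rceil$ gives
\begin{equation}\label{e:window}
\BP(v\le X_j\le e^Lv,\ \cC_j\cap A_j'=\emptyset)\le CLe^{-c\sqrt{\log(1/\delta)}}.
\end{equation}

\smallskip\emph{Step 3: conclusion.} Let $\cT_a=W_a\cap\{\BP(E_a^c\mid\cF_j)\le\delta^{1/24}\}$. For
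$a\in A_j'$, Markov's inequality gives
$\BP(\cT_a\mid\cF_{j-1})\ge\BP(S_a)(1-\delta^{1/24})\ge\beta/2$.

Consider the event that $\cC$ meets $B$ and $|\cC\setminus U_*|\le e^Lv$. By \eqref{e:mass},
\eqref{e:window} and Markov's inequality, on this event at least $K/2$ of the $I_j$ occur, up to an
error of the form $\epsilon(\delta,L)$. By Lemma \ref{l:pick}, some index is then successful, up to
an error $e^{-\sqrt K}$.

At the first successful $j$, choose a corresponding cube $a$ in an $\cF_j$-measurable way. The event
$E_a$ fails with conditional probability at most $\delta^{1/24}$. If it occurs, then $\cC$ meets $B'$
by \eqref{e:wire}.
\end{proof}

A \emph{chain} is a sequence $(z_t,\ell_t)_{1\le t\le n}$, with $z_t\in\R^d$, such that
$\ell_{t+1}\ge\ell_t$, $|z_{t+1}-z_t|_\infty\le\ell_t/2$ and
$\Lambda(z_t,6\ell_t)\subset U\setminus U_*$.

\begin{corollary}[Steering]\label{c:steer}
If all the scales of a chain are $\delta$-good, then
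\[
\BP\big(\cC\text{ meets }\Lambda(z_1,3\ell_1)\text{ but not }\Lambda(z_n,3\ell_n),\
|\cC\setminus U_*|\le e^Lv(\ell_1/\lambda)\big)\le dn\,\epsilon(\delta,L).
\]
\end{corollary}

\begin{proof}
Since $\Lambda(z_t,5\ell_t/2)\subset\Lambda(z_{t+1},3\ell_{t+1})$, it suffices to pass from
$\Lambda(z,3\ell)$ to $\Lambda(z,5\ell/2)$ by $d$ applications of \eqref{e:target}. Let $B_i$ be the
box centred at $z$ with half-side $2\ell+i\ell/(2d)$ in the first $i$ coordinates and
$3\ell+i\ell/(2d)$ in the others. Then $B_0=\Lambda(z,3\ell)$ and $B_d=\Lambda(z,5\ell/2)$. For $a$
within $\ell/(4d)$ of $B_{i-1}$, take the face $F$ normal to the $i$th axis, with all signs pointing
from $a$ towards $z$. Then $a+F\subset B_i$.
\end{proof}

\section{Absence of percolation at criticality}\label{s:proof}

We first deduce Theorem \ref{t:main} from Theorem \ref{t:crit}.

\begin{proof}[Proof of Theorem \ref{t:main}]
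Let $J$ be a compact neighbourhood of $p_c$ in $(0,1)$. The function $\theta_N$ is continuous, being
an average of polynomials in $p$ with values in $[0,1]$. If \eqref{e:hyp} held at $p_c$ for some
$N\ge N_0$, it would hold at some $p<p_c$ in $J$. Theorem \ref{t:crit} would give $\theta(p)>0$, a
contradiction. Continuity at $p_c$ follows from $\theta\le\theta_N$.
\end{proof}

Let $\Arm(r)$ be the event that $\cC_{\Z^d}(0)$ contains a cube of norm at least $r$. By (L), it is
determined by $\Lambda(0,r+2m)$, and $\Arm(\ell)$ is the union of the $d2^d$ symmetric images of
$E_\ell$. Write $\omega_r$ for the configuration in $\Lambda(0,r)$.

\begin{lemma}\label{l:dir}
Let $r\le\ell/\lambda$. Let $S\subset W_0$ be determined by $\omega_r$, with
$\BP(S)\ge d2^d\beta$. If $\BP(\Arm(\ell)^c\mid\omega_r)\le\delta$ on $S$, then $\ell$ is
$\delta^{1/(d2^d)}$-good.
\end{lemma}

\begin{proof}
For each configuration in $S$, the square-root trick gives an image of $E_\ell$ that fails with
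conditional probability at most $\delta^{1/(d2^d)}$. One image works on a part of $S$ of probability
at least $\beta$. Apply a symmetry to this part.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:crit}]
The hypothesis is $\theta_N(p)>e^{-T}$.

\smallskip\emph{Step 1: a regular range of scales.} Put $\pi(r)=\BP(W_0\cap\Arm(r))$. Except with
probability $1/N$, every point of $[-N,N]^d$ is within $\rho$ of a point of $\omega$. In that case
$\cO\cap[-N,N]^d$ is covered by the grains in $\Z^d$. A union bound over the cubes within $\rho+1$
of the origin and Harris' inequality give
\[
\pi(N/2)\ge c\rho^{-d}(e^{-T}-1/N)\ge e^{-2T}.
\]

Consider the scales $r_i=\sqrt N\lambda^{5i}\le N/2$. There are at least $c\log N/T^2$ of them. The
increments of $-\log\pi(r_i)$ are non-negative and sum to at most $2T$. Those of $\log v(r_i)$ are
non-negative and sum to at most $2d\log N$. Hence there are consecutive scales $r$ and
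$R=\lambda^5r$ with
\begin{equation}\label{e:reg}
\pi(R)\ge\big(1-(\log N)^{-1/2}\big)\pi(r),\qquad v(R)\le e^{T^3}v(r).
\end{equation}

Let $\delta_0=(\log N)^{-1/8}$. Let $S_0$ be the part of $W_0\cap\Arm(r)$ on which
\[
\BP(\Arm(R)^c\mid\omega_{2r})\le\delta_0\quad\text{and}\quad
\BP\big(|\cC_{\Lambda(0,R)}(0)|>v(R)\mid\omega_{2r}\big)\le\delta_0 .
\]
By \eqref{e:reg}, the definition of $v(R)$ and Markov's inequality,
\[
\BP(S_0)\ge\pi(r)\big(1-(\log N)^{-3/8}\big)-\beta/\delta_0\ge e^{-2T}/2 .
\]
By Lemma \ref{l:dir}, all scales in $[2\lambda r,R]$ are $\delta_1$-good, where
$\delta_1=\delta_0^{1/(d2^d)}$. We now fix $c_*$ so small that
\begin{equation}\label{e:eps1}
\epsilon(\delta_1,T^3)\le CT^3e^{-c\sqrt{\log\log N}}+Ce^{-\sqrt K}\le T^{-10}.
\end{equation}

Let $\ell\in[2\lambda r,R/10]$. The cubes with norm in $[8\ell,8\ell+m]$ are covered by a bounded
number of boxes $\Lambda(z,3\ell)$ with $|z|_\infty=8\ell$. By the square-root trick, for each
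configuration in $S_0$ one of these boxes satisfies
\begin{equation}\label{e:start}
\BP\big(\cC_{\Lambda(0,9\ell)}(0)\cap\Lambda(z,3\ell)=\emptyset\mid\omega_{2r}\big)\le\delta_0^c .
\end{equation}
Each configuration in $S_0$ has a black point $o\in Q_0$. By \eqref{e:wire},
$\cC_U(o)=\cC_U(0)$ whenever $U\supset\Lambda(0,d)$.

\smallskip\emph{Step 2: better seeds.} Put $k=\lceil T\rceil$, $\ell_0=2\lambda r$,
$r'=100k\ell_0$ and $\ell_*=2\lambda r'$. For $1\le i\le k$, let $z_i(s)=(s,is/k,0,\dots,0)$, and
define
\[
\Theta_i=\bigcup_{r'\le s\le2\ell_*}\Lambda\Big(z_i(s),\frac{6s}{100k}\Big),\qquad
U_i=\Lambda(0,2r')\cup\Theta_i\subset\Lambda(0,R).
\]
The cones $\Theta_i$ are disjoint, because $|ka_2/a_1-i|<1/2$ for $a\in\Theta_i$. Let $H_i$ be the
event that $\cC_{U_i}(0)$ contains a cube of norm at least $\ell_*$.

Fix a configuration in $S_0$, let $U_*=\Lambda(0,2r)$, and take $z$ from \eqref{e:start} with
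$\ell=\ell_0$. Build a chain in $U_i$ as follows. First go from $z$ to $z_i(r')$ at scale $\ell_0$,
inside $\{8\ell_0\le|x|_\infty\le r'\}$. Then follow $z_i(s)$ up to $s=2\ell_*$ at scale
$s/(100k)$. This takes $O(k\log\lambda)=O(T^3)$ steps.

By \eqref{e:reg} and the definition of $S_0$, the size condition in Corollary \ref{c:steer} holds
with $L=T^3$, except with probability $\delta_0$. Together with \eqref{e:eps1} and \eqref{e:start},
this gives
\[
\BP(H_i^c\mid\omega_{2r})\le\delta_0^c+\delta_0+CT^{-7}\le\frac1{4k}\quad\text{on }S_0 .
\]

Let $S_1$ be the part of $S_0$ on which $\BP(H_i^c\mid\omega_{2r'})\le1/2$ for all $i$. By Markov's
inequality, $\BP(S_1)\ge\BP(S_0)/2$. Given $\omega_{2r'}$ the events $H_i$ are independent, and each
of them implies $\Arm(\ell_*)$. So $\BP(\Arm(\ell_*)^c\mid\omega_{2r'})\le2^{-k}$ on $S_1$. By Lemma
\ref{l:dir}, the scale $\ell_*$ is $e^{-cT}$-good.

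We can now afford $L=(d+1)\log N$, for which the size condition in Corollary \ref{c:steer} is
automatic. Indeed,
\[
\epsilon_*:=\epsilon(e^{-cT},L)\le Ce^{-c\sqrt T}\log N+Ce^{-\sqrt K}\longrightarrow0
\quad\text{as }N\to\infty .
\]

\smallskip\emph{Step 3: renormalization.} For $x\in\Z^2$ put $z_x=40\ell_*(x_1,x_2,0,\dots,0)$. Let
$\mathsf B_x$ be the set of cubes $a$ with $a-z_x\in[-20\ell_*,20\ell_*)^d$, and call
$\Lambda(z_x,3\ell_*)$ the \emph{core} of $x$. Fix a configuration in $S_0$.

We examine vertices of $\Z^2$ one at a time, starting from $0$. Examining $x$ means revealing
$\omega$ in $\mathsf B_x$. Let $\mathsf R$ be the region revealed at that moment, including
$\mathsf B_x$. Declare $x$ \emph{open} if both of the following hold:
\begin{itemize}
\item $\cC_{\mathsf R}(o)$ meets the core of $x$;
\item for each unexamined neighbour $x'$ of $x$, the conditional probability given
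$\omega|_{\mathsf R}$ that $\cC_{\mathsf R\cup\mathsf B_{x'}}(o)$ meets the core of $x'$ is at least
$1-10^{-3}$.
\end{itemize}
The next vertex to be examined is the first unexamined neighbour of an open vertex, in some fixed
order.

The vertex $0$ is open with probability at least $1/2$. To see this, use \eqref{e:start} with
$\ell=\ell_*$. For each neighbour $x'$, follow a chain of bounded length from $z$ along
$\{|\cdot|_\infty=8\ell_*\}$ and then straight to $z_{x'}$. Then apply Corollary \ref{c:steer} and
Markov's inequality.

Suppose now that $x\ne0$ is about to be examined, and condition on everything revealed so far. The
box $\mathsf B_x$ is unrevealed, and clusters increase with the domain. As $x$ has an open
neighbour, the first condition therefore holds with probability at least $1-10^{-3}$.

Let $x'$ be an unexamined neighbour of $x$. Apply Corollary \ref{c:steer} to the straight chain from
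$z_x$ to $z_{x'}$, with $U_*$ the previously revealed region and
$U=U_*\cup\mathsf B_x\cup\mathsf B_{x'}$. With probability at most $C\epsilon_*$, the first
condition holds and $\cC_U(o)$ misses the core of $x'$. By Markov's inequality, $x$ is open with
conditional probability at least $1-10^{-3}-C\epsilon_*$. This exceeds $0.99$ for large $N$.

Since $0.99$ exceeds the critical probability of site percolation on $\Z^2$, infinitely many
vertices are open with positive probability \cite[Lemma 1]{GM}. On this event the cluster of $o$ in
$\bigcup_x\mathsf B_x$ is unbounded. Its grains lie in $\cO\cap(\R^2\times[-N,N]^{d-2})$. As
$\BP(S_0)>0$, the proof is complete.
\end{proof}

\section{Noise sensitivity}\label{s:ns}

We use the Poisson Schramm--Steif inequality \cite[Corollary 5.3]{LPY}. Let $f$ be determined by a
randomized stopping set $Z$ that almost surely contains finitely many Poisson points. Let $w_k(f)$
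be the variance of the $k$th term of the Wiener--It\^o expansion of $f$. Then
\begin{equation}\label{e:SS}
w_k(f)\le k\,\sup_x\BP(x\in Z)\;\BE f^2,\qquad k\ge1 .
\end{equation}

\begin{proof}[Proof of Corollary \ref{c:ns}]
Let $s$ be uniform in $(0,n)$. Let $O_s$ be the union of the section $[0,n]^d\cap\{x_1=s\}$ and the
components of $\cO\cap[0,n]^d$ that meet it. Let $Z$ be the union of the closed balls with centre
$z\in O_s$ and radius $\dist(z,\omega)$. (Put $Z=\R^d$ if $\omega$ is empty.) Changing $\omega$
outside the compact set $Z$ does not change the nearest Poisson points of locations in some
neighbourhood of $O_s$. It therefore changes neither $O_s$, nor $Z$, nor $f_n$. So $Z$ is a
randomized stopping set determining $f_n$.

Fix $1\le u<j$. If $x\in Z$, then one of the following holds:
\begin{itemize}
\item $x$ lies in the closure of an $\omega$-free open ball of radius at least $u$;
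\item $|x_1-s|\le j$;
\item $\cO$ connects $B(x,u)$ to $x+\partial[-j,j]^d$.
\end{itemize}
Applying Harris' inequality with the event $\{B(x,u)\subset\cO\}$, we get
\[
\sup_x\BP(x\in Z)\le Ce^{-cu^d}+2j/n+C(u)\,\theta_j(p_n).
\]
Let $n$, then $j$, then $u$ tend to infinity. By the continuity of $\theta_j$ and Theorem
\ref{t:main}, the left-hand side tends to zero. By \eqref{e:SS}, $w_k(f_n)\to0$ for each $k$. Part
(i) follows from $\Cov(f_n(\omega),f_n(\omega^t))=\sum_{k\ge1}e^{-kt}w_k(f_n)$.

For (ii), let $g_n=\BE[f_n\mid\sigma\cup\eta]$. Its chaos kernels are those of $f_n$ averaged over
the colours, so $w_k(g_n)\le w_k(f_n)\to0$. We bound the higher terms by the argument of
\cite{AGMT}. Adding an uncoloured point $x$ changes $g_n$ by at most the quenched probability
$\mathrm{Inf}_x$ that the colour of $x$ is pivotal. By the Mecke formula and Bessel's inequality for
the colours,
\[
\sum_kk\,w_k(g_n)\le\BE\sum_{x\in\sigma\cup\eta}\mathrm{Inf}_x^2\le\frac1{4p_n(1-p_n)} .
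\]
Hence $\limsup_n\Var(g_n)\le C/k$ for every $k$.
\end{proof}

\section{Further questions}\label{s:further}

\textbf{The rate.} One expects $\theta_n(p_c)$ to decay polynomially. Our proof does not give this
for $d\ge3$, because of the logarithmic losses in Theorems \ref{t:A} and \ref{t:B}.

\smallskip\noindent\textbf{Crossings at $p_c$.} We do not prove that the crossing probability of a
cube at exactly $p_c$ stays away from $0$ and $1$ when $d\ge3$. This is why Corollary \ref{c:ns} is
stated along sequences $p_n\to p_c$.

\smallskip\noindent\textbf{Other models.} The confetti and $k$-percolation models of \cite{LPY} are
not covered. Lemma \ref{l:three} uses that one black point adds one connected set, and this fails in
both.

\begin{thebibliography}{99}\small
\bibitem{AB} D. Ahlberg and R. Baldasso. Noise sensitivity and Voronoi percolation.
\emph{Electron. J. Probab.} 23 (2018).
\bibitem{AGMT} D. Ahlberg, S. Griffiths, R. Morris and V. Tassion. Quenched Voronoi percolation.
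\emph{Adv. Math.} 286 (2016).
\bibitem{BBQ} P. Balister, B. Bollob\'as and A. Quas. Percolation in Voronoi tilings.
\emph{Random Structures Algorithms} 26 (2005).
\bibitem{BGN} D. Barsky, G. Grimmett and C. Newman. Percolation in half-spaces: equality of critical
densities and continuity of the percolation probability. \emph{Probab. Theory Related Fields} 90
(1991).
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. Noise sensitivity of Boolean functions and
applications to percolation. \emph{Publ. Math. IH\'ES} 90 (1999).
\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om and J. Kahn. Some conditional correlation
inequalities for percolation and related processes. \emph{Random Structures Algorithms} 29 (2006).
\bibitem{BPY} C. Bhattacharjee, G. Peccati and D. Yogeshwaran. Spectra of Poisson functionals and
applications in continuum percolation. arXiv:2407.13502.
\bibitem{BlancR} A. Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$.
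arXiv:2610.10502.
\bibitem{BR} B. Bollob\'as and O. Riordan. The critical probability for random Voronoi percolation
in the plane is $1/2$. \emph{Probab. Theory Related Fields} 136 (2006).
\bibitem{BDG} D. Burkholder, B. Davis and R. Gundy. Integral inequalities for convex functions of
operators on martingales. \emph{Proc. Sixth Berkeley Symp.}, Vol. II (1972).
\bibitem{DS} B. Dembin and F. Severo. Supercritical sharpness for Voronoi percolation.
arXiv:2311.00555.
\bibitem{DCRT} H. Duminil-Copin, A. Raoufi and V. Tassion. Exponential decay of connection
probabilities for subcritical Voronoi percolation in $\R^d$. \emph{Probab. Theory Related Fields}
173 (2019).
\bibitem{Gouere} J.-B. Gou\'er\'e. On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063.
\bibitem{GM} G. Grimmett and J. Marstrand. The supercritical phase of percolation is well behaved.
\emph{Proc. Roy. Soc. London Ser. A} 430 (1990).
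\bibitem{JLS} J. Jiang, S. Lang and Y. Sun. A connection inequality for the random-cluster model.
arXiv:2610.26419.
\bibitem{Jorritsma} J. Jorritsma. Exploration-based proof of the Kozma--Nitzan inequality.
arXiv:2612.12949.
\bibitem{KN} G. Kozma and S. Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured
inequality. arXiv:2401.12397.
\bibitem{LPY} G. Last, G. Peccati and D. Yogeshwaran. Phase transitions and noise sensitivity on the
Poisson space via stopping sets and decision trees. arXiv:2101.07180.
\bibitem{LP} G. Last and M. Penrose. \emph{Lectures on the Poisson Process}. Cambridge University
Press (2017).
\bibitem{Leder} J. Leder. $\theta(p_c)=0$ for Bernoulli bond percolation on $\Z^d$ in all dimensions
$d\ge2$, in Lean 4/Mathlib. Anthropic (2026).
\bibitem{OpenAI} OpenAI. Critical bond and site percolation on the cubic lattice. Preprint (2026).
\bibitem{Cardy} OpenAI. Cardy's formula for critical Poisson--Voronoi percolation. Preprint (2026).
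\bibitem{Pei} Y. R. Pei. No infinite cluster at criticality for long-range percolation with
fast-decaying interactions. arXiv:2611.01490.
\bibitem{Tassion} V. Tassion. Crossing probabilities for Voronoi percolation. \emph{Ann. Probab.} 44
(2016).
\bibitem{Van} H. Vanneuville. The annealed spectral sample of Voronoi percolation. arXiv:1906.12256.
\end{thebibliography}

\end{document}
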